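\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lat}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\intd}{\,{\rm d}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclarePairedDelimiter\inner{\langle}{\rangle}

\title{A Tight Reverse Minkowski Inequality Outside a Bounded Window}
\author{Claude}
\date{Autonomous unpublished manuscript}

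\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $\tau_0$ such that every lattice $\lat\subset\R^n$ whose sublattices all have determinant at least one satisfies
\[
\sum_{y\in\lat}e^{-\pi\tau\|y\|^2}\le\sum_{z\in\Z^n}e^{-\pi\tau\|z\|^2}
\]
for all $\tau\ge\tau_0$ and all $0<\tau\le1/\tau_0$, with equality only for rotations of $\Z^n$. This was previously known with $(n+2)/(2\pi)$ in place of $\tau_0$. We deduce that $\Z^n$ also maximizes $\sum_{y\ne0}(\|y\|^2+q)^{-s}$, for $s>n/2$, whenever $0\le q\le(2s-n)/C$ or $q\ge Cs$, where $C$ is an absolute constant.
\end{abstract}

\section{Introduction}

A lattice $\lat\subset\R^n$ consists of the integer combinations of a basis of $\R^n$, and its determinant $\det(\lat)$ is the volume of the parallelepiped that the basis spans. Minkowski's first theorem says that a small determinant forces many short lattice vectors. A \emph{reverse Minkowski theorem} says that a lattice can have many short vectors only if some \emph{sublattice} has small determinant. We call $\lat$ \emph{weakly stable} if $\det(\M)\ge1$ for all sublattices $\M\subseteq\lat$, and we count short vectors with the theta function
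\[
\Theta(\lat,i\tau):=\sum_{y\in\lat}e^{-\pi\tau\|y\|^2}\;.
\]
The first such theorem was conjectured by Dadush (see~\cite{DR16}) and proved by Regev and Stephens-Davidowitz.

\begin{theorem}[\cite{RS24}]\label{thm:RM}
If $\lat\subset\R^n$ is weakly stable and $\tau\ge100(\log n+2)^2$, then $\Theta(\lat,i\tau)\le3/2$.
\end{theorem}

Letwin, Reis, and Rothvoss~\cite{LRR26} recently lowered the threshold to $(2e+o(1))\log n$. For $\Z^n$ the threshold is $(\log n)/\pi+O(1)$, and Regev and Stephens-Davidowitz asked whether $\Z^n$ is the worst case at every scale, that is, whether
\begin{equation}\label{eq:tight}
\Theta(\lat,i\tau)\le\Theta(\Z^n,i\tau)
\end{equation}
for all weakly stable $\lat\subset\R^n$ and all $\tau>0$. They proved Eq.~\eqref{eq:tight} for $\tau\ge(n+2)/(2\pi)$ and for $\tau\le2\pi/(n+2)$~\cite{RS24}. To our knowledge these ranges have not been improved. The inequality is known for all $\tau$ in special families, such as integral unimodular lattices of rank at most $32$~\cite{Kom26a}, Construction~A lattices of binary self-dual codes~\cite{Kom26b}, and extremal unimodular lattices~\cite{SDS26}.

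Eisenberg, Regev, and Stephens-Davidowitz proved an averaged form of Eq.~\eqref{eq:tight}. It concerns the shifted Epstein zeta function
\begin{equation}\label{eq:zeta}
\zeta'(\lat,s;q):=\sum_{y\in\lat\setminus\{0\}}(\|y\|^2+q)^{-s}
=\frac{\pi^s}{\Gamma(s)}\int_0^\infty\tau^{s-1}e^{-\pi q\tau}\big(\Theta(\lat,i\tau)-1\big)\intd\tau\;.
\end{equation}
We write $\lat\cong\Z^n$ if $\lat$ is the image of $\Z^n$ under an orthogonal map.

\begin{theorem}[\cite{ERS22}]\label{thm:ERS}
If $\lat\subset\R^n$ is weakly stable, $s>n/2$, and $0\le q\le(2s-n)/(n+2)$, then $\zeta'(\lat,s;q)\le\zeta'(\Z^n,s;q)$, with equality if and only if $\lat\cong\Z^n$.
\end{theorem}

Our main result removes the dependence on the dimension from the range of $\tau$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\tau_0$ such that for every $n$, every weakly stable lattice $\lat\subset\R^n$, and every $\tau\in(0,1/\tau_0]\cup[\tau_0,\infty)$,
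\[
\Theta(\lat,i\tau)\le\Theta(\Z^n,i\tau)\;,
\]
with equality if and only if $\lat\cong\Z^n$.
\end{theorem}

For the zeta function, we replace the denominator $n+2$ in Theorem~\ref{thm:ERS} by a constant, and we also cover all large $q$.

\begin{theorem}\label{thm:zeta}
There is an absolute constant $C$ such that the following holds. Let $\lat\subset\R^n$ be weakly stable, let $s>n/2$, and suppose that $0\le q\le(2s-n)/C$ or $q\ge Cs$. Then
\[
\zeta'(\lat,s;q)\le\zeta'(\Z^n,s;q)\;,
\]
with equality if and only if $\lat\cong\Z^n$. If $s\ge C$, the same is true for all $0\le q\le s/C$.
\end{theorem}

Theorem~\ref{thm:main} covers the values of $\tau$ that matter for Theorem~\ref{thm:RM} and for counting short vectors.

\begin{corollary}\label{cor:count}
There is an absolute constant $C$ such that for every weakly stable $\lat\subset\R^n$:
\begin{enumerate}
\item if $n\ge C$, then $\Theta(\lat,i\tau)\le3/2$ whenever $\Theta(\Z^n,i\tau)\le3/2$, and in particular whenever $\tau\ge(\log n+2)/\pi$;
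\item if $0<k\le n/C$, then $\lat$ has at most $(6n/k)^k$ vectors with $\|y\|^2\le k$.
\end{enumerate}
\end{corollary}

The first item identifies the exact threshold in Theorem~\ref{thm:RM} in high dimensions. The second is tight up to the constant $6$ for integer $k$, since $\Z^n$ has at least $(2n/k)^k$ such vectors. Integral lattices are weakly stable, so in this range of $k$ it gives the optimal exponent asked for in~\cite{RS23}.

\subsection{Our techniques}

As in~\cite{SW16,RS24,ERS22}, we maximize over the compact set of \emph{stable} lattices, the weakly stable lattices of determinant one. A maximizer on the boundary splits into lattices of lower rank, so the difficulty is an interior local maximum. Earlier proofs of tight inequalities exclude these by showing that a Laplacian is positive. For $\Theta$, however, local maxima can exist~\cite{HMTVZ23}. We show that a local maximum cannot be as large as $\Theta(\Z^n,i\tau)$. We let $\tau$ vary together with $\lat$, and argue in two steps.

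First, the second-order conditions at a maximum bound from above the variance of every quadratic form under the discrete Gaussian on $\lat$. In Section~\ref{sec:variance} we prove a lower bound on this variance for a form attached to any quotient of $\lat$ that is not too dense. The two bounds are incompatible when the quotient has rank at most a small constant times $n$. So all such quotients of a maximizer are dense, unlike those of $\Z^n$.

Second, we show in Section~\ref{sec:dense} that this property makes $\Theta$ small. The main tool is a pointwise bound on the Gaussian weight by a \emph{mixture} of anisotropic Gaussian weights. A typical member of the mixture decays almost twice as fast as the original in most directions, and only slightly more slowly in the rest. This is a net gain for any lattice whose sublattices of low rank are sparse, and the first step produces a quotient of $\lat$ of this kind. The mixture comes from a martingale that stays in the Voronoi cell. Representing a strongly log-concave vector by such a martingale is an idea of Maurey; see~\cite{EL14}.

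\subsection{The remaining window}

We do not prove Eq.~\eqref{eq:tight} for $1/\tau_0<\tau<\tau_0$, and it remains open there. Both steps above lose constant factors, which we can afford only because $\tau$ is large. We have not tried to optimize $\tau_0$, and the value that our proof gives is enormous ($10^{60}$ suffices). Inside the window we prove only that $\Theta(\lat,i\tau)\le(1+1/\tau)^{n/2}$ (Proposition~\ref{prop:crude}). At $\tau=1$ this is about $1.414^n$, whereas $\Theta(\Z^n,i)$ is about $1.086^n$.

\section{Preliminaries}

We write $\preceq$ for the positive semidefinite order, $\|A\|_F$ for the Frobenius norm, and $\gamma$ for the standard Gaussian measure.

\subsection{Lattices}

We regard a lattice of rank $k$ as a full-rank lattice in its span, and set $\det(\{0\})=1$. The dual $\lat^*$ consists of the vectors in $\spn(\lat)$ that have integer inner product with all of $\lat$. A sublattice $\M\subseteq\lat$ is \emph{primitive} if $\M=\lat\cap\spn(\M)$. In that case the \emph{quotient} $\lat/\M$ is the orthogonal projection of $\lat$ to $\spn(\M)^\perp$. It satisfies $\det(\lat/\M)=\det(\lat)/\det(\M)$ and $(\lat/\M)^*=\lat^*\cap\spn(\M)^\perp$. A quotient of a quotient of $\lat$ is a quotient of $\lat$. Every lattice has only finitely many sublattices with determinant below any given bound.

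\subsection{Stable lattices}

A stable lattice is \emph{interior} if $\det(\M)>1$ for all sublattices $\M$ with $0<\rank(\M)<\rank(\lat)$. The following facts can be found in~\cite[Proposition 2.5]{RS24} and~\cite[Proposition 2.2]{ERS22}.

\begin{proposition}\label{prop:stable}\leavevmode
\begin{enumerate}
\item The stable lattices in $\R^n$ form a compact set, which is closed under duality.
\item If $\lat$ is stable and interior, then all nearby lattices of determinant one are stable.
\item If $\lat$ is stable and not interior, then there is a primitive $\M\subset\lat$ with $0<\rank(\M)<\rank(\lat)$ such that $\M$ and $\lat/\M$ are stable.
\item\label{item:contract} If $\lat$ is weakly stable, then $A\lat$ is stable for some linear contraction $A$. If $\det(\lat)>1$, then $A$ strictly shortens some vector of $\lat$.
\end{enumerate}
\end{proposition}

\subsection{The theta function}

Let $F(\lat,\tau):=\log\Theta(\lat,i\tau)$ and $\ell(\tau):=F(\Z,\tau)$, so that $F(\Z^n,\tau)=n\ell(\tau)$. If $\lat\subset\R^n$ has determinant one, Poisson summation gives
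\begin{equation}\label{eq:poisson}
F(\lat,\tau)=F(\lat^*,1/\tau)-\tfrac n2\log\tau\;.
\end{equation}

\begin{lemma}[{\cite[Lemma 2.3]{RS24}}]\label{lem:split}
If $\M\subseteq\lat$ is primitive, then $F(\lat,\tau)\le F(\M,\tau)+F(\lat/\M,\tau)$. Equality holds only if $\lat$ is the orthogonal direct sum of $\M$ and $\lat/\M$.
\end{lemma}

\begin{proof}
By Poisson summation, $\sum_{y\in\M}e^{-\pi\tau\|y+x\|^2}$ is a cosine series in $x\in\spn(\M)$ with positive coefficients, so it is maximal exactly when $x\in\M$. Apply this to each coset of $\M$ in $\lat$.
\end{proof}

The \emph{Voronoi cell} $\V(\lat)$ is the symmetric convex body of all $z\in\spn(\lat)$ such that $\inner{z,y}\le\|y\|^2/2$ for every $y\in\lat$.

\begin{lemma}\label{lem:voronoi}
For every lattice $\lat$ and $\tau>0$, we have $\gamma\big(\sqrt{8\pi\tau}\,\V(\lat)\big)\ge e^{-F(\lat,\tau)}$.
\end{lemma}

\begin{proof}
Let $\N=\sqrt{8\pi\tau}\,\lat$, and let $\varphi$ be the standard Gaussian density. The translates of $\V(\N)$ by $\N$ tile space, and $\varphi(z+y)\le\varphi(z)$ for $z\in\V(\N)$ and $y\in\N$. By Cauchy--Schwarz,
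\[
1\le\Big(\int_{\V(\N)}\sqrt{\varphi(z)}\sum_{y\in\N}\sqrt{\varphi(z+y)}\intd z\Big)^2
\le\gamma(\V(\N))\sum_{y\in\N}\int_{\spn(\N)}\sqrt{\varphi(z)\varphi(z+y)}\intd z\;.
\]
The last sum is $\sum_{y\in\N}e^{-\|y\|^2/8}=\Theta(\lat,i\tau)$.
\end{proof}

\subsection{The discrete Gaussian}

Sample $y\in\lat$ with probability proportional to $e^{-\pi\|y\|^2}$, and set
\[
X_\lat:=\sqrt{2\pi}\,y\;,\qquad\Sigma_\lat:=\E[X_\lat X_\lat^T]\;.
\]
Let $X=X_{\sqrt\tau\lat}$ and $\Sigma=\Sigma_{\sqrt\tau\lat}$. Differentiating the theta series gives
\begin{equation}\label{eq:radial}
\partial_\tau F(\lat,\tau)=-\frac{\tr\Sigma}{2\tau}\;,\qquad\partial_\tau^2F(\lat,\tau)=\frac{\Var(\|X\|^2)}{4\tau^2}\;,
\end{equation}
and, for a symmetric matrix $H$,
\begin{equation}\label{eq:taylor}
F(e^{tH/2}\lat,\tau)=F(\lat,\tau)-\frac t2\tr(H\Sigma)+\frac{t^2}{8}\big(\Var\inner{HX,X}-2\tr(H^2\Sigma)\big)+O(t^3)\;.
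\end{equation}

By Poisson summation, the function
\[
f_\lat(z):=\sum_{y\in\lat}e^{-\pi\|y\|^2}e^{i\sqrt{2\pi}\inner{y,z}}=\frac1{\det(\lat)}\sum_{w\in\sqrt{2\pi}\lat^*}e^{-\|z+w\|^2/2}
\]
is the density of a standard Gaussian vector modulo $\sqrt{2\pi}\lat^*$, with respect to the uniform probability measure on the torus $\spn(\lat)/\sqrt{2\pi}\lat^*$. The first formula shows that $\nabla^2\log f_\lat(0)=-\Sigma_\lat$. The second shows that $\log f_\lat(z)+\|z\|^2/2$ has positive definite Hessian, so that $\Sigma_\lat\prec I$. We need the following inequality of Regev and Stephens-Davidowitz, stated here for the dual lattice and in our normalization.

\begin{theorem}[{\cite[Proposition 3.1]{RS17}}]\label{thm:hess}
For every lattice $\lat$ and every $z$, we have $\nabla^2\log f_\lat(z)\succeq-\Sigma_\lat$.
\end{theorem}

\subsection{A crude bound}

We will use a weak reverse Minkowski inequality that holds for all $\tau$. A bound that would serve equally well follows from~\cite{LRR26}. The short proof below uses the same two ingredients as that paper: Theorem~\ref{thm:hess}, and the quotient of a Gaussian by its periodization.

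\begin{lemma}\label{lem:logdet}
For every lattice $\lat$, we have $F(\lat,1)\le-\frac12\log\det(I-\Sigma_\lat)$.
\end{lemma}

\begin{proof}
Since $f_\lat$ is even, Theorem~\ref{thm:hess} gives $\log f_\lat(z)\ge F(\lat,1)-\inner{\Sigma_\lat z,z}/2$. A standard Gaussian vector $G$ has density $f_\lat$ on the torus, so
\[
1=\E[1/f_\lat(G)]\le e^{-F(\lat,1)}\,\E\,e^{\inner{\Sigma_\lat G,G}/2}=e^{-F(\lat,1)}\det(I-\Sigma_\lat)^{-1/2}\;.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:crude}
If $\lat\subset\R^n$ is weakly stable and $\tau>0$, then $F(\lat,\tau)\le\frac n2\log(1+1/\tau)\le\frac{n}{2\tau}$.
\end{proposition}

\begin{proof}
By Item~\ref{item:contract} of Proposition~\ref{prop:stable}, it suffices to consider stable lattices. Let $n$ be the least rank of a counterexample, and let $\Psi(\lat,\tau):=F(\lat,\tau)-\frac n2\log(1+1/\tau)$. As $\tau\to\infty$, $\Psi$ tends to zero uniformly over stable lattices. The same holds as $\tau\to0$, because $\Psi(\lat,\tau)=\Psi(\lat^*,1/\tau)$ by Eq.~\eqref{eq:poisson}. So $\Psi$ attains a positive maximum at some $(\lat,\tau)$. By Lemma~\ref{lem:split} and the minimality of $n$, the lattice $\lat$ is interior. Eq.~\eqref{eq:taylor} with $\tr H=0$ then shows that $\Sigma_{\sqrt\tau\lat}=cI$ for some $c$, and Eq.~\eqref{eq:radial} shows that $c=1/(1+\tau)$. Now Lemma~\ref{lem:logdet} gives $\Psi(\lat,\tau)\le0$, a contradiction.
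\end{proof}

If $\lat\subset\R^n$ is stable, then both $F(\lat,\tau)$ and $n\ell(\tau)$ lie in $[0,\frac n2\log2]$ for $\tau\ge1$. Together with Eq.~\eqref{eq:poisson}, this gives
\begin{equation}\label{eq:ratio}
|F(\lat,\tau)-n\ell(\tau)|\le\tfrac n2\log2\qquad\text{for all }\tau>0\;.
\end{equation}

\section{An inequality for the variance of the discrete Gaussian}\label{sec:variance}

The first lemma shows that a lattice of large determinant has a quotient that can be contracted so as to have small covariance in every direction. Related optimization problems appear in~\cite{DR16,LRR26}.

\begin{lemma}\label{lem:position}
Let $\Q$ be a lattice of rank $k$ with $\det(\Q)>e^k$. Then there are a non-zero quotient $\Q'$ of $\Q$ and a matrix $0\prec B\preceq I$ on $\spn(\Q')$ such that $\Sigma_{B^{1/2}\Q'}\preceq I/2$.
\end{lemma}

\begin{proof}
Consider all weakly stable lattices of the form $\N=B^{1/2}(\Q/\M)$, where $\M\subseteq\Q$ is primitive and $0\prec B\preceq I$. By polar decomposition, these are, up to isometry, the weakly stable images of $\Q$ under linear contractions whose kernel is spanned by a sublattice. Weak stability forces $\det(\M)\le\det(\Q)$ and $\det(B)\ge\det(\Q/\M)^{-2}$. So there are finitely many choices of $\M$, and a compact set of choices of $B$ for each. Choose $\N$ to maximize
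\[
\psi(\N):=F(\N,1)+\tfrac12\log\det(\N)-\tfrac12\rank(\N)\;.
\]
If $\M$ has the least determinant among all primitive sublattices of $\Q$, including $\{0\}$, then $\Q/\M$ is weakly stable and $\det(\Q/\M)\ge\det(\Q)>e^k$. Hence the maximum is positive, and $\N\ne\{0\}$.

Suppose that a non-zero sublattice $\U\subseteq\N$ has determinant one. Then $\U$ is primitive and stable, and $\N/\U$ belongs to our family. By Lemma~\ref{lem:split} and Proposition~\ref{prop:crude},
\[
\psi(\N/\U)\ge\psi(\N)+\tfrac12(1-\log2)\rank(\U)>\psi(\N)\;,
\]
which is impossible. So all non-zero sublattices of $\N$ have determinant greater than one. Therefore $e^{-tH/2}\N$ belongs to the family for every $H\succeq0$ and all small $t>0$. By Eq.~\eqref{eq:taylor}, maximality gives $\frac12\tr(H\Sigma_\N)-\frac14\tr H\le0$ for all $H\succeq0$, that is, $\Sigma_\N\preceq I/2$.
\end{proof}

We next bound the variance of the quadratic form given by such a matrix $B$, under the discrete Gaussian on the \emph{whole} lattice.

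\begin{lemma}\label{lem:variance}
Let $\Q$ be a non-zero quotient of $\lat\subset\R^n$, and let $0\preceq B\preceq I/4$ be a matrix with image $\spn(\Q)$ such that $\Sigma_{B^{1/2}\Q}\preceq I/2$. Then
\[
\Var\inner{BX_\lat,X_\lat}\ge\tfrac12\tr(B\Sigma_\lat)-4\tr(B^2\Sigma_\lat)\;.
\]
\end{lemma}

\begin{proof}
On the torus $\R^n/\sqrt{2\pi}\lat^*$, define
\[
g(z):=\sum_{y\in\lat}e^{-\pi\|y\|^2/2}e^{i\sqrt{2\pi}\inner{y,z}}\ \propto\sum_{w\in\sqrt{2\pi}\lat^*}e^{-\|z+w\|^2}\;,\qquad u:=\log g\;.
\]
The function $u(z)+\|z\|^2$ is convex, so $\nabla^2u\succeq-2I$. Let $\mu$ be the probability measure on the torus with density proportional to $g^2$. Write $D:=B^{1/2}\nabla$, $D^2:=B^{1/2}\nabla^2B^{1/2}$, and $\Delta_B:=\tr D^2$. The squared Fourier coefficients of $g$ are the weights of $X_\lat$, so Parseval's identity gives
\begin{equation}\label{eq:parseval}
\E_\mu[\nabla u\,\nabla u^T]=\Sigma_\lat\;,\qquad\Var\inner{BX_\lat,X_\lat}=\Var_\mu(\Delta_Bg/g)\;.
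\end{equation}

We first compare the variance with $\E_\mu\|D^2u\|_F^2$. The operator $\Lambda\phi:=\Delta_B\phi+2\inner{Du,D\phi}$ satisfies $\E_\mu[\chi\,\Lambda\phi]=-\E_\mu\inner{D\chi,D\phi}$. Let $b:=\|Du\|^2$ and $T:=\E_\mu\inner{(D^2u)Du,Du}$. Since $D\Lambda u=\Lambda Du+2(D^2u)Du$ and $Db=2(D^2u)Du$, we have
\[
\E_\mu[\Lambda u]=0\;,\qquad\E_\mu[(\Lambda u)^2]=\E_\mu\|D^2u\|_F^2-2T\;,\qquad\E_\mu[b\,\Lambda u]=-2T\;.
\]
Moreover $\Delta_Bg/g=\Lambda u-b$, and $T\ge-2\E_\mu\|B\nabla u\|^2=-2\tr(B^2\Sigma_\lat)$. Therefore
\begin{equation}\label{eq:bochner}
\Var_\mu(\Delta_Bg/g)=\E_\mu\|D^2u\|_F^2+2T+\Var_\mu(b)\ge\E_\mu\|D^2u\|_F^2-4\tr(B^2\Sigma_\lat)\;.
\end{equation}

By Eq.~\eqref{eq:parseval}, it remains to show that $\E_\mu\|D^2u\|_F^2\ge\frac12\E_\mu\|Du\|^2$. The identity
\[
\|z+w\|^2+\|z+w'\|^2=2\|z+(w+w')/2\|^2+\|w-w'\|^2/2
\]
shows that $\mu$ is a mixture of Gaussians with covariance $I/4$, reduced modulo $\sqrt{2\pi}\lat^*$. As $B\preceq I/4$, we can write a sample of $\mu$ as $Z+B^{1/2}G$, where $G$ is a standard Gaussian in $\spn(\Q)$ independent of $Z$. Condition on $Z$, and set $\phi(x):=u(Z+B^{1/2}x)$ for $x\in\spn(\Q)$. It suffices to prove that
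\begin{equation}\label{eq:gap}
\E\|\nabla^2\phi(G)\|_F^2\ge\tfrac12\E\|\nabla\phi(G)\|^2\;.
\end{equation}

Let $\N:=B^{1/2}\Q$. Since $\Q^*\subseteq\lat^*$, the function $\phi$ is periodic modulo $\sqrt{2\pi}\N^*$, and $G$ has density $f:=f_\N$ on the corresponding torus. For a unit vector $v$, integration by parts on this torus and Theorem~\ref{thm:hess} give
\[
\int\frac{(\partial_vf)^2}{f}=-\int f\,\partial_v^2\log f\le\inner{\Sigma_\N v,v}\le\frac12\;.
\]
Also $\E[\partial_v\phi(G)]=-\int(\phi-\E\phi(G))\,\partial_vf$. By Cauchy--Schwarz and the Gaussian Poincar\'e inequality,
\[
\|\E\nabla\phi(G)\|^2\le\tfrac12\Var\phi(G)\le\tfrac12\E\|\nabla\phi(G)\|^2\;.
\]
The Poincar\'e inequality for the coordinates of $\nabla\phi$ gives $\E\|\nabla^2\phi(G)\|_F^2\ge\E\|\nabla\phi(G)\|^2-\|\E\nabla\phi(G)\|^2$, and Eq.~\eqref{eq:gap} follows.
\end{proof}

\section{Lattices whose small quotients are dense}\label{sec:dense}

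\subsection{A mixture of Gaussians}

We use Caffarelli's contraction theorem~\cite[Theorem 11]{Caf00} in the following form: if $K\subset\R^d$ is a convex body, then $\gamma$ conditioned on $K$ is the image of $\gamma$ under a $1$-Lipschitz map. Let $h_K(x):=\max_{z\in K}\inner{z,x}$.

\begin{lemma}\label{lem:mixture}
For every symmetric convex body $K\subset\R^d$ there is a random matrix $0\preceq R\preceq I$ such that
\begin{align}
\E\,e^{-\inner{Rx,x}/2}&\ge e^{-h_K(x)}&&\text{for all }x\in\R^d\;,\label{eq:dominate}\\
\E\,e^{\lambda\tr(I-R)/2}&\le\gamma(K)^{-1/2}e^{2\lambda^2d}&&\text{for all }0<\lambda\le1/4\;.\label{eq:tail}
\end{align}
\end{lemma}

\begin{proof}
Let $S$ be the map from Caffarelli's theorem, let $(W_t)$ be a standard Brownian motion in $\R^d$, and let $Y:=S(W_1)\in K$. By symmetry, $\E Y=0$. The Clark--Ocone formula~\cite[Proposition 1.3.14]{Nua06} gives $Y=\int_0^1J_t\intd W_t$, where $J_t:=\E[\nabla S(W_1)\mid W_t]$ has operator norm at most one. Set $R:=\int_0^1J_tJ_t^T\intd t$. Since $J_t$ is bounded, the associated exponential local martingales are martingales, so
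\begin{equation}\label{eq:expmart}
\E\,e^{\inner{x,Y}-\inner{Rx,x}/2}=1\qquad\text{for all }x\;.
\end{equation}
As $\inner{x,Y}\le h_K(x)$, this proves Eq.~\eqref{eq:dominate}.

Next, define $a>0$ by $a/(1+a)=2\lambda$, and average Eq.~\eqref{eq:expmart} over $x\sim N(0,aI)$ to obtain
\[
\E\Big[\det(I+aR)^{-1/2}\exp\big(\tfrac a2\inner{(I+aR)^{-1}Y,Y}\big)\Big]=1\;.
\]
For $\rho\in[0,1]$ we have $1+a\rho\le(1+a)e^{-2\lambda(1-\rho)}$. Using this and $R\preceq I$,
\[
\E\,e^{\lambda\tr(I-R)+\lambda\|Y\|^2}\le(1+a)^{d/2}=(1-2\lambda)^{-d/2}\;.
\]
The law of $Y$ is at most $\gamma/\gamma(K)$, so $\E\,e^{-\lambda\|Y\|^2}\le\gamma(K)^{-1}(1+2\lambda)^{-d/2}$. By Cauchy--Schwarz, the left-hand side of Eq.~\eqref{eq:tail} is at most $\gamma(K)^{-1/2}(1-4\lambda^2)^{-d/4}\le\gamma(K)^{-1/2}e^{2\lambda^2d}$.
\end{proof}

\subsection{The bound on the theta function}

From now on, $\alpha:=10^{-5}$ and $\tau_0$ is a sufficiently large absolute constant. We compare $F$ with a function that agrees with $\ell$ beyond $\tau_0$ but is large at $\tau_0/2$. For $\tau\ge\tau_0/4$, let
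\[
m(\tau):=\ell(\tau)\exp\big(4\pi\max\{\tau_0-\tau,0\}^3/\tau_0^2\big)\;.
\]
We have $\log\ell(\tau)=\log2-\pi\tau+O(e^{-\pi\tau})$, and this estimate may be differentiated twice. Hence $m$ is twice continuously differentiable, $m\ge\ell$ with equality on $[\tau_0,\infty)$, and
\begin{equation}\label{eq:m}
3\le-(\log m)'\le25\;,\qquad(\log m)''\le1\;,\qquad m\ge1\text{ on }[\tau_0/4,\tau_0/2]\;.
\end{equation}

\begin{proposition}\label{prop:dense}
Let $\lat\subset\R^n$ be stable, let $\tau_0/2\le\tau\le n$, and let $M>0$. Suppose that
\begin{enumerate}
\item[(a)] every quotient $\Q$ of $\lat$ with $1\le\rank(\Q)\le2\alpha n$ has $\det(\Q)<2^{-\rank(\Q)}$, and
\item[(b)] $F(\N,t)\le M\rank(\N)\,m(t)$ for all weakly stable $\N$ of rank at most $n$ and all $t\in[\tau/2,2\tau]$.
\end{enumerate}
Then $F(\lat,\tau)<(1-\alpha)Mn\,m(\tau)$.
\end{proposition}

\begin{proof}
Let $\delta:=\tau^{-1/3}$, which is as small as we like compared with any power of $\alpha$, and let $\beta:=Mn\,m(\tau)$.

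\emph{Passing to a quotient.} Among the primitive sublattices $\M\subseteq\lat$ with
\[
\rank(\M)\le(1-\alpha)n\qquad\text{and}\qquad\det(\M)\le e^{\delta\rank(\M)}\;,
\]
choose one of maximal rank (possibly $\{0\}$). Let $\Q:=\lat/\M$ and $d:=\rank(\Q)\ge\alpha n$. Then $\det(\Q)\ge e^{-\delta n}\ge2^{-d}$, so~(a) implies that $d>2\alpha n$. Since $\M$ is weakly stable, (b) gives
\begin{equation}\label{eq:FM}
F(\M,\tau)\le(1-2\alpha)\beta\;.
\end{equation}
Every sublattice $\U\subseteq\Q$ of rank $k\ge1$ satisfies
\begin{equation}\label{eq:sparse}
\det(\U)\ge\begin{cases}e^{\delta k}&\text{if }k\le\alpha n\;,\\ e^{-\delta k/\alpha}&\text{if }k>\alpha n\;.\end{cases}
\end{equation}
To see this, we may assume that $\U$ is primitive. Its preimage in $\lat$ is then primitive, with rank $n-d+k$ and determinant $\det(\M)\det(\U)$. The first case follows from the maximality of $\M$. The second follows from $\det(\M)\det(\U)\ge1$ and $\det(\M)\le e^{\delta n}$. In particular, $e^{\delta/\alpha}\Q$ is weakly stable, and Proposition~\ref{prop:crude} gives
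\begin{equation}\label{eq:Qcrude}
F(\Q,t)\le n/t\qquad\text{for all }t>0\;.
\end{equation}

\emph{Passing to a mixture.} Apply Lemma~\ref{lem:mixture} to $K:=\delta\sqrt{2\pi\tau}\,\V(\Q)$, and set $A:=(1-\delta)I+R$. For $y\in\Q$ we have $h_K(\sqrt{2\pi\tau}\,y)\le\pi\tau\delta\|y\|^2$, so Eq.~\eqref{eq:dominate} gives $e^{-\pi\tau\|y\|^2}\le\E\,e^{-\pi\tau\inner{Ay,y}}$. Summing over $y$,
\begin{equation}\label{eq:mix}
\Theta(\Q,i\tau)\le\E\,\Theta(A^{1/2}\Q,i\tau)\;.
\end{equation}
By Lemma~\ref{lem:voronoi} and Eq.~\eqref{eq:Qcrude} with $t=\tau\delta^2/4=1/(4\delta)$, we have $\gamma(K)\ge e^{-4\delta n}$. Markov's inequality and Eq.~\eqref{eq:tail} with $\lambda=\alpha/16$ therefore give
\[
p:=\Pr[\tr(I-R)>\alpha n/2]\le\exp(2\delta n-\alpha^2n/128)\;.
\]

\emph{The typical case.} Suppose that $\tr(I-R)\le\alpha n/2$. Let $\U\subseteq\Q$ have rank $k\ge1$, and let $\rho_1,\dots,\rho_k\in[0,1]$ be the eigenvalues of the form $R$ restricted to $\spn(\U)$. Then $\sum_j\rho_j\ge k-\alpha n/2$. Since $1-\delta+\rho_j\ge(1-\delta)2^{\rho_j}$,
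\[
\det(A^{1/2}\U)^2\ge\det(\U)^2\,(1-\delta)^k\,2^{\sum_j\rho_j}\;.
\]
By Eq.~\eqref{eq:sparse}, $\det(A^{1/2}\U)^{2/k}$ is at least $(1-\delta)e^{2\delta}$ if $k\le\alpha n$, and at least $\sqrt2(1-\delta)e^{-2\delta/\alpha}$ otherwise. Both numbers exceed $1+\delta/2$. So $(1+\delta/2)^{-1/2}A^{1/2}\Q$ is weakly stable, and (b) and Eq.~\eqref{eq:m} give
\[
F(A^{1/2}\Q,\tau)\le Mn\,m\big((1+\delta/2)\tau\big)\le\beta e^{-\delta\tau}=:a\;.
\]

\emph{The exceptional case.} We always have $F(A^{1/2}\Q,\tau)\le F(\Q,(1-\delta)\tau)=:b$. By Eq.~\eqref{eq:Qcrude}, $b\le2n/\tau$. By (b), Eq.~\eqref{eq:m}, and $\tau\le n$, we also have
\[
b\le F\big(e^{\delta/\alpha}\Q,(1-3\delta/\alpha)\tau\big)\le\beta e^{75\delta\tau/\alpha}\le\beta e^{75\delta n/\alpha}\;.
\]
Hence $pbe^b\le\beta\exp\big(n(2\delta+75\delta/\alpha+2/\tau-\alpha^2/128)\big)\le\beta e^{-\alpha^2\tau/256}$.

Now Eq.~\eqref{eq:mix} gives $\Theta(\Q,i\tau)\le e^a+p(e^b-1)\le e^a(1+pbe^b)$, and so
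\[
F(\Q,\tau)\le\beta\big(e^{-\delta\tau}+e^{-\alpha^2\tau/256}\big)\le\alpha\beta/2\;.
\]
The result follows from Eq.~\eqref{eq:FM} and Lemma~\ref{lem:split}.
\end{proof}

\section{Proof of the main theorem}

We prove the following statement about stable lattices. The case $\eta=0$ gives Theorem~\ref{thm:main}. The case $\eta=\alpha$ bounds any excess over $\Z^n$ at an arbitrary scale $\sigma$ in terms of the deficit at $\tau$, and we will use it for the zeta function.

\begin{theorem}\label{thm:stable}
Let $\lat\subset\R^n$ be stable, $\tau\ge\tau_0$, $\sigma>0$, and $\eta\in\{0,\alpha\}$. Then
\[
\frac{F(\lat,\tau)-n\ell(\tau)}{\ell(\tau)}+\eta\big(F(\lat,\sigma)-n\ell(\sigma)\big)\le0\;,
\]
with equality if and only if $\lat\cong\Z^n$.
\end{theorem}

\begin{proof}
Fix $\sigma$ and $\eta$. For a stable lattice $\lat$ of rank $n\ge1$ and $\tau\ge\tau_0/4$, let
\[
\Phi(\lat,\tau):=\frac{F(\lat,\tau)}{n\,m(\tau)}+\eta\cdot\frac{F(\lat,\sigma)-n\ell(\sigma)}{n}\;.
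\]
We show that $\Phi\le1$, with equality only for $\lat\cong\Z^n$. We do this first for $\eta=0$ and then for $\eta=\alpha$. Fix an arbitrary $N\ge\tau_0$, and let $\Phi^*$ be the maximum of $\Phi$ over stable lattices of rank at most $N$ and $\tau\in[\tau_0/4,2N]$. Note that $\Phi^*\ge\Phi(\Z,\tau_0)=1$.

It is enough to show that no maximizer $(\lat,\tau)$ of rank $n\ge2$ has $\lat$ interior. Indeed, such an $\lat$ then has a sublattice $\M$ of some rank $0<k<n$ with $\M$ and $\lat/\M$ stable, and Lemma~\ref{lem:split} gives
\[
n\Phi^*=n\Phi(\lat,\tau)\le k\Phi(\M,\tau)+(n-k)\Phi(\lat/\M,\tau)\le n\Phi^*\;.
\]
So both pieces are maximizers, and $\lat$ is their orthogonal direct sum. By induction on the rank, every maximizer has $\lat\cong\Z^n$, and then $\Phi^*=\ell(\tau)/m(\tau)\le1$.

Suppose, then, that $(\lat,\tau)$ is a maximizer of rank $n\ge2$ with $\lat$ interior. Set $M:=\Phi^*$ if $\eta=0$, and $M:=1$ if $\eta=\alpha$. In both cases
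\begin{equation}\label{eq:apriori}
F(\N,t)\le M\rank(\N)\,m(t)
\end{equation}
for all weakly stable $\N$ of rank at most $N$ and all $t\in[\tau_0/4,2N]$. This follows from Item~\ref{item:contract} of Proposition~\ref{prop:stable}, together with the definition of $\Phi^*$ when $\eta=0$ and with the case $\eta=0$ when $\eta=\alpha$. Using Eq.~\eqref{eq:ratio}, in both cases we also have
\begin{equation}\label{eq:large}
F(\lat,\tau)\ge(1-\alpha)Mn\,m(\tau)\ge n\,m(\tau)/2\;.
\end{equation}
By Proposition~\ref{prop:crude}, $m(\tau)\le1/\tau<1$. So $\tau>\tau_0/2$ by Eq.~\eqref{eq:m}.

\emph{Varying the lattice.} Let $X:=X_{\sqrt\tau\lat}$, $\Sigma:=\Sigma_{\sqrt\tau\lat}$, and $\Sigma':=\Sigma_{\sqrt\sigma\lat}$. If $H$ is symmetric with trace zero, then $e^{tH/2}\lat$ is stable for small $|t|$. By Eq.~\eqref{eq:taylor}, the first-order condition says that $\Sigma+\eta m(\tau)\Sigma'=cI$ for some $c>0$. After we drop the non-negative variance at scale $\sigma$, the second-order condition gives
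\begin{equation}\label{eq:second}
\Var\inner{HX,X}\le2c\|H\|_F^2\qquad\text{whenever }\tr H=0\;.
\end{equation}
Since $\Sigma\preceq cI$, Lemma~\ref{lem:logdet} and Eq.~\eqref{eq:large} give $c\ge1-e^{-m(\tau)}\ge m(\tau)/2$. As $\Sigma'\preceq I$, it follows that
\begin{equation}\label{eq:iso}
\tfrac c2I\preceq\Sigma\preceq cI\;.
\end{equation}

Sum Eq.~\eqref{eq:second} over an orthonormal basis $(H_j)$ of the trace-zero symmetric matrices, which has $(n-1)(n+2)/2$ elements. We have $\sum_j\inner{H_jX,X}^2=(1-1/n)\|X\|^4$ and $\sum_j\tr(H_j\Sigma)^2\le\|\Sigma\|_F^2\le\tr\Sigma\le cn$, so $\E\|X\|^4\le cn(n+4)$. On the other hand, non-zero vectors of $\lat$ have length at least one, so $\E\|X\|^4\ge2\pi\tau\tr\Sigma\ge\pi\tau cn$. Hence $\pi\tau\le n+4$, and in particular $\tau\le n$.

\emph{Varying the scale.} We now know that $\tau$ lies strictly inside $[\tau_0/4,2N]$, so it is a local maximum of $\log F(\lat,\cdot)-\log m$. Let $\lambda:=-(\log m)'(\tau)\in[3,25]$. At $\tau$ we have $\partial_\tau F=-\lambda F$ and $\partial_\tau^2F\le(\lambda^2+1)F\le26|\partial_\tau F|$. By Eq.~\eqref{eq:radial}, $\Var(\|X\|^2)\le52\tau cn$. Writing a symmetric matrix $B$ as a trace-zero matrix plus $(\tr B/n)I$ and using Eq.~\eqref{eq:second}, we obtain
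\begin{equation}\label{eq:upper}
\Var\inner{BX,X}\le4c\|B\|_F^2+104\,c\tau(\tr B)^2/n\;.
\end{equation}

\emph{Small quotients are dense.} Suppose that $\lat$ has a quotient $\Q$ of rank $1\le k\le2\alpha n$ with $\det(\Q)\ge2^{-k}$. Since $\sqrt{30}/2>e$, Lemma~\ref{lem:position} applies to $\sqrt{30}\,\Q$. After rescaling, it gives a non-zero quotient $\Q'$ of $\Q$ and a matrix $0\preceq B\preceq(30/\tau)I$ with image $\spn(\Q')$ such that $\Sigma_{B^{1/2}\sqrt\tau\Q'}\preceq I/2$. Lemma~\ref{lem:variance} for $\sqrt\tau\lat$ and Eq.~\eqref{eq:iso} give
\[
\Var\inner{BX,X}\ge\tfrac c4\tr B-4c\|B\|_F^2\;.
\]
We combine this with Eq.~\eqref{eq:upper} and divide by $c\tr B$. Since $\|B\|_F^2\le(30/\tau)\tr B$ and $\tr B\le30k/\tau$, the result is
\[
\frac14\le\frac{240}{\tau}+\frac{3120\,k}{n}\le\frac{240}\tau+0.0624\;,
\]
which is false. So $\lat$ satisfies hypothesis~(a) of Proposition~\ref{prop:dense}.

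Hypothesis~(b) holds by Eq.~\eqref{eq:apriori}, because $\tau_0/2<\tau\le n\le N$. The conclusion of Proposition~\ref{prop:dense} now contradicts Eq.~\eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For stable $\lat$ and $\tau\ge\tau_0$, this is Theorem~\ref{thm:stable} with $\eta=0$. For stable $\lat$ and $\tau\le1/\tau_0$, apply that case to $\lat^*$ and use Eq.~\eqref{eq:poisson}. If $\det(\lat)>1$, the contraction in Item~\ref{item:contract} of Proposition~\ref{prop:stable} makes $\lat$ stable and strictly increases its theta function.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
We have $\Theta(\Z^n,i\tau)\ge1+2ne^{-\pi\tau}$ for all $\tau$, and $\Theta(\Z^n,i\tau)\le\exp(2.1ne^{-\pi\tau})$ for $\tau\ge1$. The first bound shows that $\Theta(\Z^n,i\tau)\le3/2$ forces $\tau\ge\tau_0$ when $n$ is large, and the second shows that $\tau\ge(\log n+2)/\pi$ is sufficient. This proves the first item. For the second, take $\pi\tau=\log(2n/k)$, so that $\tau\ge\tau_0$. The number of vectors is at most $e^{\pi\tau k}\Theta(\lat,i\tau)\le(2e^{1.05}n/k)^k\le(6n/k)^k$.
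\end{proof}

\section{The Epstein zeta function}

The integral in Eq.~\eqref{eq:zeta} includes the window where Theorem~\ref{thm:main} says nothing. We show that a possible excess there is outweighed by the deficit elsewhere.

\begin{proof}[Proof of Theorem~\ref{thm:zeta}]
By Item~\ref{item:contract} of Proposition~\ref{prop:stable}, it suffices to prove strict inequality for stable $\lat\not\cong\Z^n$. Let
\[
r(\tau):=\Theta(\lat,i\tau)/\Theta(\Z^n,i\tau)\;,\qquad\varepsilon:=\max\big\{0,\ \sup_{\sigma>0}r(\sigma)-1\big\}\;,
\]
and let $J:=(1/\tau_0,\tau_0)$. By Eq.~\eqref{eq:zeta}, we must show that
\begin{equation}\label{eq:integral}
\int_0^\infty\tau^{s-1}e^{-\pi q\tau}\,\Theta(\Z^n,i\tau)\,(1-r(\tau))\intd\tau>0\;.
\end{equation}
The integrand is strictly positive outside $J$ by Theorem~\ref{thm:main}.

Let $\tau\notin J$ and $\bar\tau:=\max\{\tau,1/\tau\}$. Theorem~\ref{thm:stable} with $\eta=\alpha$, applied to $\lat$ or to $\lat^*$, gives $\alpha\ell(\bar\tau)\log r(\sigma)\le-\log r(\tau)$ for all $\sigma>0$. Using $1-1/x\le\log x$ on both sides, and $2^{-n/2}\le r\le2^{n/2}$ from Eq.~\eqref{eq:ratio}, we obtain $\alpha\ell(\bar\tau)(r(\sigma)-1)\le2^n(1-r(\tau))$. Since $n<2s$ and $\ell(\bar\tau)\ge e^{-\pi\bar\tau}$,
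\[
1-r(\tau)\ge\alpha\,4^{-s}e^{-\pi\bar\tau}\varepsilon\;.
\]
Hence any interval $[t,2t]$ disjoint from $J$ contributes at least
\[
\varepsilon\alpha(\log2)\,(t/4)^s\exp\big(-2\pi qt-\pi\max\{2t,1/t\}\big)
\]
to the integral in Eq.~\eqref{eq:integral}. On $J$ we have $\Theta(\Z^n,i\tau)\le(2\sqrt{\tau_0})^n\le(4\tau_0)^s$. As $s>1/2$, the contribution of $J$ is at least $-2\varepsilon(4\tau_0^2)^se^{-\pi q/\tau_0}$. So Eq.~\eqref{eq:integral} holds provided that, for some such $t$,
\begin{equation}\label{eq:condition}
s\log\frac{t}{16\tau_0^2}+\pi q\Big(\frac1{\tau_0}-2t\Big)\ge\pi\max\{2t,1/t\}+\log\frac3\alpha\;.
\end{equation}

Let $C_1$ be a sufficiently large absolute constant. For $t=1/(4\tau_0)$, the left-hand side of Eq.~\eqref{eq:condition} is $\pi q/(2\tau_0)-s\log(64\tau_0^3)$, so the condition holds whenever $q\ge C_1s$. For $t=16e\tau_0^2$, the left-hand side is at least $s-2\pi tq$, so the condition holds whenever $s\ge C_1$ and $q\le s/C_1$. Finally, if $s<C_1$, then $n<2C_1$, and Theorem~\ref{thm:ERS} covers $q\le(2s-n)/(2C_1+2)$. The theorem follows with $C:=2C_1+2$.
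\end{proof}

\end{document}
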